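\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{^{\mathsf T}}
\DeclareMathOperator{\dv}{div}

\title{There are only finitely many universally optimal\\ spherical codes in each dimension $n\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cohn and Kumar conjectured that for each $n\ge3$ there are only finitely many universally optimal configurations on the unit sphere in $\R^n$. This was known only for $n=3$. We prove the conjecture for all $n$, with an effective bound, together with its analogue for real projective spaces. The result follows from a theorem on configurations that are in equilibrium under every force law: such a configuration cannot be both large and evenly spread. The proof compares the Galois conjugates of the configuration with one another and uses the simple connectivity of the sphere.
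\end{abstract}

\section{Introduction}

Let $S=S^{n-1}$ be the unit sphere in $\R^n$. A \emph{configuration}, or spherical code, is a nonempty finite set $X\subset S$. Following Cohn and Kumar \cite{CK}, it is \emph{universally optimal} if it minimizes
\[
\sum_{x,y\in X,\ x\ne y} f(|x-y|^2)
\]
among all configurations of the same size, for every completely monotonic $f$ on $(0,4]$. In particular it then minimizes the Riesz energy $E_s(X)=\sum_{x\ne y}|x-y|^{-s}$ for every $s>0$.

Examples include the regular polygons, simplices and cross polytopes, the icosahedron, the $600$-cell, and the minimal vectors of the $E_8$ and Leech lattices \cite{CK}. A computer search \cite{BBCGKS} found two further candidates, with $40$ points in $\R^{10}$ and $64$ points in $\R^{14}$. Griess \cite{Gr} constructed the second from the Barnes--Wall lattice, along with many related codes with few cosines, and raised the question of which such constructions lead to universal optima. His $256$-point code in $\R^{16}$, enlarged by the $32$ signed coordinate vectors, was proved universally optimal by Cohn, de Laat and Leijenhorst \cite{CLL}.

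The basic question about the classification is whether there can be arbitrarily large examples in a fixed dimension. Cohn and Kumar write \cite[\S1]{CK}:
\begin{quote}
We conjecture that for each $n\ge3$ there are only finitely many universal optima in $\R^n$, but we cannot prove it even for $n=4$.
\end{quote}

\subsection*{Previous results}

A configuration is \emph{balanced} if it is in equilibrium under every force law depending only on distance. Equivalently, for every $x\in X$ and every real $t$,
\begin{equation}\label{bal}
\sum_{y\in X,\ x\cdot y=t}y\ \in\ \R x .
\end{equation}
Universal optima are balanced. Leech \cite{Le} classified the balanced configurations in $\R^3$ in 1957. His list gives the conjecture for $n=3$ \cite{CK}, and it underlies the classification of universal optima in $\mathbb{RP}^2$ by Cohn and Woo \cite{CW}. No such list is known for $n\ge4$. In high dimensions a balanced configuration need not have any symmetry, as Cohn, Elkies, Kumar and Sch\"urmann showed \cite{CEKS}.

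For $n\ge4$, the nonexistence results I know of each exclude only finitely many sizes $N$ in a given dimension. There is no universal optimum with $n+1<N<2n$ \cite[Proposition 1.4]{CK}, and none with $(n,N)=(4,24)$ \cite{24}, as was conjectured in \cite{CCEK}. Finiteness is known for configurations that form $Q$-polynomial association schemes, by Martin and Williford \cite{MW}. Universal optima need not have that structure; the $600$-cell does not.

\subsection*{New results}

Throughout, $n\ge3$ and $d=n-1$. The letter $C$ denotes effectively computable absolute constants.

\begin{theorem}\label{main}
For each $n\ge3$ there are, up to isometry, only finitely many universally optimal configurations in $S^{n-1}$. Each has at most $\exp\exp\exp(Cn^3)$ points. The same two conclusions hold for
\begin{enumerate}
\item[(a)] balanced configurations that maximize the minimum distance for their size;
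\item[(b)] configurations that minimize $E_s$ for an unbounded set of exponents $s>0$;
\item[(c)] universally optimal configurations in $\mathbb{RP}^{n-1}$.
\end{enumerate}
\end{theorem}

In (c) the potentials are the completely monotonic functions of the squared chordal distance $1-(x\cdot y)^2$ between lines.

Theorem \ref{main} follows from a result that does not mention optimality. For a configuration of $N$ points, let $A(X)$ be the largest number of its points in a closed Euclidean ball of radius $N^{-1/d}$. This quantity stays bounded for evenly spread configurations.

\begin{theorem}\label{cluster}
Every balanced configuration $X\subset S^{n-1}$, $n\ge3$, satisfies
\[
|X|\le \exp\exp\big(e^{Cn^3}A(X)^{2n+2}\big).
\]
\end{theorem}

Regular polygons show that both theorems fail for $n=2$. Theorem \ref{cluster} also rules out large balanced configurations as solutions of single optimization problems. The \emph{strength} of $X$ is the largest $t$ such that $X$ is a spherical $t$-design, that is, such that all polynomials of degree at most $t$ have the same mean over $X$ as over $S$.

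\begin{theorem}\label{conseq}
Fix $n\ge3$, and let $X$ run through a sequence of balanced configurations in $S^{n-1}$ with $N=|X|\to\infty$. Then:
\begin{enumerate}
\item[(a)] the strength of $X$ is $o(N^{1/d})$;
\item[(b)] a nonzero homogeneous polynomial of degree $o(N^{1/d})$ vanishes on $X$;
\item[(c)] for each fixed $s>0$, only finitely many members of the sequence minimize $E_s$.
\end{enumerate}
\end{theorem}

For comparison with (a), there are $N$-point designs of strength at least a constant times $N^{1/d}$ \cite{BRV}. Part (c) with $s=n-2$ shows that the balanced harmonic optima studied in \cite{BBCGKS} have bounded size in each dimension.

\subsection*{Outline}

The inner products of a balanced configuration are totally real algebraic numbers. If $A(X)$ is bounded, those between nearby points have bounded denominators. It is then enough to bound the degree of the field generated by their squares, because a norm computation bounds the distance between nearby points from below. This reduction is in the spirit of \cite{MW}, where the degree bound comes from the $Q$-polynomial structure.

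The main work here is to bound the degree without such structure. Each field embedding $\sigma$ gives a conjugate configuration $x\mapsto x^\sigma$. We show that at least a third of the conjugates are \emph{generic}: they satisfy no relation that is quadratic in $x^\sigma$ and of low degree in $x$. For two generic conjugates, condition \eqref{bal} forces a dichotomy. Either they are orthogonal even after multiplication by low-degree polynomials in $x$, or $x^\tau=\pm U(x)x^\sigma$ for a map $U\colon S\to O(n)$ whose entries are spherical harmonics of a single degree. A dimension count bounds families of the first kind, and the simple connectivity of $S$ bounds families of the second kind. Ramsey's theorem then bounds the number of conjugates.

\paragraph{Conventions.} A \emph{form} is a homogeneous polynomial on $\R^n$. Matrices carry the Frobenius norm. We use two standard facts.

\begin{itemize}
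\item[(M)] (Milnor \cite{Mi}.) A subset of $\R^i$, $i\ge1$, defined by polynomial equations of degree at most $k$, $k\geq 1$, has at most $k(2k-1)^{i-1}$ connected components.
\item[(S)] If a real square matrix $W$ satisfies $a\T\Omega Wa=0$ for all vectors $a$ and all skew-symmetric $\Omega$, then $W$ is scalar. Indeed, the hypothesis says that $Wa\in\R a$ for every $a$.
\end{itemize}

\section{Two lemmas on polynomials}

Divide $[-1,1]^d$ into $H^d$ congruent closed cubes, called cells. Let $P$ be a nonzero real polynomial on $\R^d$ of degree at most $k$, where $0\le k\le H$. The first lemma is a standard estimate of Vitushkin type (compare \cite{Wo}). The second rests on the classical proof of Kolmogorov's inequality for conjugate functions.

\begin{lemma}\label{zeros}
The zero set of $P$ meets at most $8^dkH^{d-1}$ cells.
\end{lemma}

\begin{proof}
We may assume $k\ge1$. For each cell meeting the zero set, choose a face (possibly the cell itself) of least dimension $i$ that meets it.

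If $i=0$, the face is a grid vertex at which $P$ vanishes. By the Schwartz--Zippel lemma there are at most $k(H+1)^{d-1}$ of these.

If $i\ge1$, then $P$ has no zero on the relative boundary of the face. So the relative interior of the face contains a whole component of the zero set of $P$ in the affine span of the face. There are $\binom di(H+1)^{d-i}$ possible spans, and by (M) each contains at most $k(2k-1)^{i-1}$ chosen faces.

Hence there are at most $\sum_{i=0}^d\binom di k(2H)^{d-1}$ chosen faces. Each lies in at most $2^d$ cells.
\end{proof}

\begin{lemma}\label{logder}
Let $\Lambda>0$ and $1\le l\le d$. The proportion of cells meeting the set $\mathcal E=\{|\partial_lP|\ge\Lambda|P|\}$ is at most
\[
2\cdot8^d\,k/H+5\sqrt{k/\Lambda}.
\]
\end{lemma}

\begin{proof}
A cell that meets $\mathcal E$ but is not contained in it meets the zero set of one of the two nonzero polynomials $\partial_lP\pm\Lambda P$. By Lemma \ref{zeros}, the first term accounts for these cells. It remains to show that $\mathcal E$ occupies at most a proportion $5\sqrt{k/\Lambda}$ of the volume of the cube. Since $\pi\sqrt2<5$, this follows from Fubini's theorem and Markov's inequality once we know that
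\begin{equation}\label{kolm}
\int_{-1}^1|q'/q|^{1/2}\,dx\le2\pi\sqrt{2k}
\end{equation}
for every nonzero real polynomial $q$ in one variable of degree at most $k$.

We may assume $q$ is not constant. List its roots with multiplicity, and replace each root in the upper half-plane by its complex conjugate. Call the resulting numbers $w_j$, and put $f(z)=\sum_j(z-w_j)^{-1}$. On the real line $q'/q=\operatorname{Re}f$. In the upper half-plane $\operatorname{Re}(\mathrm if)>0$, so $u=\operatorname{Re}\sqrt{\mathrm if}$ is a positive harmonic function there, and $u\ge(|f|/2)^{1/2}$. A positive harmonic function dominates the Poisson integral of its boundary values, so
\[
\int_\R\frac{u(x)\,dx}{\pi(1+x^2)}\le u(\mathrm i)\le|f(\mathrm i)|^{1/2}\le\sqrt k .
\]
This gives \eqref{kolm}.
\end{proof}

\section{Eigenfunctions with values in the orthogonal group}

The next proposition is the step that fails on the circle. The conservation law in its proof is the standard one for harmonic maps into Lie groups \cite{Uh}. Let $\Delta=\dv\operatorname{grad}$ be the Laplacian of $S$, applied entrywise to matrices.

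\begin{proposition}\label{rigid}
Let $O_0,\dots,O_r\colon S\to O(n)$ be smooth maps with $O_0=I$. Suppose that for all $i\ne k$ there is a constant $\lambda_{ik}>0$ such that
\[
\Delta(O_iO_k\T)=-\lambda_{ik}\,O_iO_k\T .
\]
Then $r+1\le3^{n^3}$.
\end{proposition}

\begin{proof}
Put $\omega_i=O_i\T\,\mathrm dO_i$. These are $1$-forms with values in the skew-symmetric matrices, and $\omega_0=0$. For $i\neq k$ and $U=O_iO_k\T$ we have
\[
\mathrm dU=O_i(\omega_i-\omega_k)O_k\T,\qquad U\T \mathrm dU=O_k(\omega_i-\omega_k)O_k\T .
\]
With $e$ running over an orthonormal basis of a tangent space,
\[
\dv(U\T \mathrm dU)=\sum_e(\partial_eU)\T\partial_eU-\lambda_{ik}I .
\]
The left side is skew-symmetric and the right side is symmetric, so both vanish. Using the left side, and the trace of the right side, we get
\begin{equation}\label{two}
\dv\big(O_k(\omega_i-\omega_k)O_k\T\big)=0,\qquad |\omega_i-\omega_k|^2=n\lambda_{ik}
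\end{equation}
at every point of $S$.

Let $V$ be the real linear span of $\omega_0,\dots,\omega_r$. By the second identity and $\omega_0=0$, the $\omega_i$ are distinct and their pointwise inner products are constant on $S$. So every element of $V$ has constant pointwise norm, and evaluation at one point is injective on $V$. Therefore
\[
\dim V\le d\binom n2\le n^3 .
\]
For fixed $k$ the differences $\omega_i-\omega_k$ span $V$. So the first identity in \eqref{two} gives
\begin{equation}\label{coclosed}
\dv(O_k\gamma O_k\T)=0\qquad\text{for all }\gamma\in V .
\end{equation}

Consider $\Phi(\omega)=\mathrm d\omega+\omega\wedge\omega$. This is a polynomial map of degree at most $2$ from $V$ into a finite-dimensional space of matrix-valued $2$-forms. By the Maurer--Cartan equation, $\Phi(\omega_k)=0$ for every $k$. The derivative of $\Phi$ at $\omega_k$ is
\[
\gamma\ \longmapsto\ \mathrm d\gamma+\omega_k\wedge\gamma+\gamma\wedge\omega_k=O_k\T\,\mathrm d(O_k\gamma O_k\T)\,O_k .
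\]
If $\gamma\in V$ is in its kernel, then $O_k\gamma O_k\T$ is closed. As $S$ is simply connected, $O_k\gamma O_k\T=\mathrm dg$ for a matrix-valued function $g$. By \eqref{coclosed}, $g$ is harmonic on $S$, hence constant. Thus $\gamma=0$.

The derivative is therefore injective, so each $\omega_k$ is an isolated point of $\Phi^{-1}(0)$. By (M), this set has at most $3^{\dim V}$ components.
\end{proof}

\section{Galois conjugates of a balanced configuration}

Let $X$ be a balanced configuration of $N$ points. Write $k_t(x)$ for the number of $y\in X$ with $x\cdot y=t$. Taking the inner product of \eqref{bal} with $x$ shows that
\begin{equation}\label{shell}
\sum_{y\in X,\ x\cdot y=t}y=k_t(x)\,t\,x .
\end{equation}

\begin{lemma}\label{arith}
Every inner product $t$ of points of $X$ is a totally real algebraic number. If $B$ is an integer with $k_t(x)\le B$ for all $x\in X$, then $B!\,t$ is an algebraic integer. For each $N$ there are only finitely many balanced $N$-point configurations up to isometry.
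\end{lemma}

\begin{proof}
Define a matrix $T$, indexed by the points $x$ with $k_t(x)>0$, by $T_{xy}=1/k_t(x)$ if $x\cdot y=t$ and $T_{xy}=0$ otherwise. By \eqref{shell}, $T$ multiplies each coordinate function by $t$. Some coordinate function is nonzero, so $t$ is an eigenvalue of $T$.

The matrix $T$ is rational. It is the product of a positive diagonal matrix and a symmetric matrix, so all its eigenvalues are real. This proves the first claim. The second holds because $B!\,T$ has integer entries. For given $N$ there are finitely many possible matrices $T$, hence finitely many possible inner products and Gram matrices.
\end{proof}

Let $K\subset\R$ be the totally real number field generated by the inner products of $X$.

\begin{lemma}\label{conj}
Suppose that no nonzero quadratic form vanishes on $X$. For each embedding $\sigma\colon K\to\R$ there are unit vectors $x^\sigma\in\R^n$, indexed by $x\in X$, with $x^\sigma\cdot y^\sigma=\sigma(x\cdot y)$. For every real function $g$ on the set of inner products of $X$, and every $x\in X$,
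\begin{equation}\label{joint}
\sum_{y\in X}g(x\cdot y)\,y^\sigma=\Big(\sum_{y\in X}g(x\cdot y)\,\sigma(x\cdot y)\Big)x^\sigma .
\end{equation}
\end{lemma}

\begin{proof}
Let $W=\sum_yyy\T$. By \eqref{shell}, each $x\in X$ is an eigenvector of $W$. So for skew-symmetric $\Omega$ the quadratic form $a\T\Omega Wa$ vanishes on $X$, hence identically. By (S), $W=(N/n)I$.

The Gram matrix $G$ of $X$ therefore satisfies $G^2=(N/n)G$. So does the real symmetric matrix $\sigma(G)$, which has unit diagonal. Thus $\sigma(G)$ is positive semidefinite, and its trace shows that it has rank $n$. It is the Gram matrix of unit vectors $x^\sigma$ spanning $\R^n$.

Take the inner product of \eqref{shell} with $z\in X$ and apply $\sigma$. Since the $z^\sigma$ span $\R^n$, we obtain
\[
\sum_{y\in X,\ x\cdot y=t}y^\sigma=k_t(x)\,\sigma(t)\,x^\sigma .
\]
Multiply by $g(t)$ and sum over $t$.
\end{proof}

The function $g$ in \eqref{joint} is arbitrary. In particular it may involve other embeddings of $K$, and we will use this freedom.

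\section{Proof of Theorem \ref{cluster}}

Let $X$ be balanced, and put $N=|X|$, $A=A(X)$ and $\rho=N^{-1/d}$. Define the integers
\[
p=\frac{n(n+1)}2,\qquad R=(32n)^nA,\qquad B=(9nR)^nA,\qquad L=B!\,.
\]
They depend only on $n$ and $A$. In numerical estimates we use $L\ge4nR$ and $p\ge6$ without comment. If $N<R^d$ the theorem holds, so assume $N\ge R^d$. Put
\[
H=\Big\lfloor\frac1{R\rho}\Big\rfloor\ge1,\qquad h=\lfloor HL^{-6p}\rfloor .
\]
Then
\begin{equation}\label{NH}
(RH)^d\le N\le(2RH)^d .
\end{equation}

\subsection{Rich cells}

Project $X$ radially to the boundary of $[-1,1]^n$. Choose a facet that receives at least $N/(2n)$ points, identify it with $[-1,1]^d$, and divide it into $H^d$ cells. We say that a point of $X$ \emph{belongs} to a cell if its projection lies in that cell. A nonzero form restricts to a nonzero polynomial on the facet.

Radial projection from the facet back to $S$ does not increase distances. A cell has side $2/H\le4R\rho$, so
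\begin{equation}\label{near}
|x-y|\le4nR\rho\qquad\text{if $x$ and $y$ belong to a common cell.}
\end{equation}
A ball of radius $4nR\rho$ in $\R^n$ can be covered by $(1+8nR)^n$ balls of radius $\rho$, so it contains at most $B$ points of $X$. Thus if $t=x\cdot y$ with $x,y$ as in \eqref{near}, then $k_t(z)\le B$ for every $z\in X$. By Lemma \ref{arith},
\begin{equation}\label{integral}
L\,(x\cdot y)\ \text{ is an algebraic integer if $x$ and $y$ belong to a common cell.}
\end{equation}

Call a cell \emph{rich} if no nonzero quadratic form vanishes at all the points belonging to it.

\begin{lemma}\label{rich}
There are at least $4H^d/R$ rich cells.
\end{lemma}

\begin{proof}
Divide each cell into $(4nR)^d$ congruent subcubes. Each has diameter at most $\rho$, and so receives at most $A$ points. In a cell that is not rich, Lemma \ref{zeros}, rescaled and with $k=2$, shows that at most $2\cdot8^d(4nR)^{d-1}$ subcubes are occupied. By \eqref{NH}, the number of points belonging to such cells is at most
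\[
\frac N{R^d}\cdot2\cdot8^d(4nR)^{d-1}A\le\frac N{4n}.
\]
So at least $N/(4n)$ points belong to rich cells. The number of rich cells is therefore at least
\[
\frac{N}{4n\,(4nR)^dA}\ge\frac{H^d}{(4n)^nA}\ge\frac{4H^d}R .\qedhere
\]
\end{proof}

In particular there is a rich cell, so Lemma \ref{conj} applies.

\subsection{Many conjugates are generic}

Let $K_0\subset K$ be the field generated by the \emph{squares} of the inner products, and let $m=[K_0:\Q]$. Extend each embedding of $K_0$ to $K$ in one way, and let $\Sigma$ be the resulting set of $m$ embeddings $K\to\R$. Our aim is to bound $m$ in terms of $n$ and $A$.

Call $\sigma\in\Sigma$ \emph{generic} if the following holds. Whenever $F$ is a symmetric $n\times n$ matrix of forms of a common degree $k\le6h$, and
\begin{equation}\label{relation}
(x^\sigma)\T F(x)\,x^\sigma=0\qquad\text{for all }x\in X,
\end{equation}
we have $F=0$.

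\begin{lemma}\label{generic}
At least $m/3$ elements of $\Sigma$ are generic.
\end{lemma}

\begin{proof}
The idea is that $F$ is nearly constant on most cells, while for many $\sigma$ the conjugates of the points in a rich cell are far from lying on a quadric.

In each rich cell $Q$ choose points $y_1,\dots,y_p$ such that the matrices $y_iy_i\T$ form a basis of the symmetric matrices. Their Gram determinant
\[
\theta_Q=\det\big((y_i\cdot y_j)^2\big)_{i,j=1}^p
\]
is a nonzero element of $K_0$. By \eqref{integral}, $L^{2p}\theta_Q$ is an algebraic integer. Each $\sigma(\theta_Q)$ is nonzero and is the Gram determinant of the matrices $y_i^\sigma(y_i^\sigma)\T$, which have norm $1$. So $0<\sigma(\theta_Q)\le1$. Taking the norm from $K_0$ to $\Q$ gives
\[
\prod_{\sigma\in\Sigma}\sigma(\theta_Q)\ge L^{-2pm}.
\]
Say that $Q$ is \emph{good} for $\sigma$ if $\sigma(\theta_Q)\ge L^{-4p}$. Then each rich cell is good for at least half of the elements of $\Sigma$.

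Let $\beta$ be the proportion of $\sigma\in\Sigma$ for which at least a quarter of the rich cells are good. Double counting gives $\frac12\le\beta+\frac14(1-\beta)$, so $\beta\ge\frac13$. Fix such a $\sigma$. By Lemma \ref{rich}, a proportion at least $1/R$ of all cells are good for it. We show that $\sigma$ is generic.

Let $Q$ be good. The Gram matrix of the basis $y_i^\sigma(y_i^\sigma)\T$ has trace $p$, so the product of any $p-1$ of its eigenvalues is at most $(p/(p-1))^{p-1}<4$. Its least eigenvalue is therefore at least $L^{-4p}/4$. It follows that every real symmetric matrix $F_0$ satisfies
\begin{equation}\label{norming}
\max_i\big|(y_i^\sigma)\T F_0\,y_i^\sigma\big|\ge\frac{L^{-2p}}{2\sqrt p}\,\|F_0\| .
\end{equation}

Suppose that $F\ne0$ has degree $k\le 6h$ and satisfies \eqref{relation}. Regard $F$ as a polynomial map on the facet. Let $z_i\in Q$ be the projection of $y_i$, and let $z_0$ maximize $\|F\|$ on $Q$. By homogeneity $(y_i^\sigma)\T F(z_i)y_i^\sigma=0$. So \eqref{norming}, applied to $F(z_0)$, gives
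\[
\frac{L^{-2p}}{2\sqrt p}\|F(z_0)\|\le\max_i\|F(z_0)-F(z_i)\|\le\frac{2d}H\max_{l}\max_{z\in Q}\|\partial_lF(z)\| .
\]
Put $\Lambda=HL^{-3p}$. Then for some $l$ and some $z\in Q$,
\[
\|\partial_lF(z)\|\ge\Lambda\|F(z_0)\|\ge\Lambda\|F(z)\| .
\]
Hence some entry $P$ of $F$, which is not the zero polynomial, satisfies $|\partial_lP(z)|\ge\Lambda|P(z)|$.

There are at most $n^3$ pairs $(P,l)$, and $k\le6h\le HL^{-5p}$. By Lemma \ref{logder}, the proportion of good cells is at most
\[
n^3\big(2\cdot8^dL^{-5p}+5L^{-p}\big)\le6n^3L^{-p}<1/R .
\]
This is a contradiction.
\end{proof}

For a generic $\sigma$ we record three consequences of the definition. The forms in them have degree at most $6h$.

\begin{itemize}
\item[(G1)] A form $P$ that vanishes on $X$ is zero. (Take $F=PI$.)
\item[(G2)] Write $x_1^\sigma$ for the first coordinate of $x^\sigma$. If $P(x)x^\sigma_1=0$ for all $x\in X$, then $P=0$. (Take $F=Pe_1e_1\T$.)
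\item[(G3)] Let $W$ be an $n\times n$ matrix of forms of a common degree. If $W(x)x^\sigma\in\R x^\sigma$ for all $x\in X$, then $W(\xi)$ is scalar for every $\xi\in\R^n$. (Take $F=\Omega W+(\Omega W)\T$ with $\Omega$ skew-symmetric, and use (S).)
\end{itemize}

\subsection{The dichotomy}

Give $S$ its rotation-invariant probability measure. Let $Z_j(\xi,y)$ be the reproducing kernel of the space of spherical harmonics of degree $j$. For $y\in S$ we regard it as a harmonic form of degree $j$ in $\xi$. For $\xi,y\in S$ it equals $\zeta_j(\xi\cdot y)$, where $\zeta_j$ is a Gegenbauer polynomial. For $\sigma,\tau\in\Sigma$ define
\[
M_j^{\tau\sigma}(\xi)=\sum_{y\in X}Z_j(\xi,y)\;y^\tau(y^\sigma)\T .
\]
This is an $n\times n$ matrix of harmonic forms of degree $j$, and $M_j^{\sigma\tau}$ is its transpose.

Let $\mathcal G$ be the graph whose vertices are the generic elements of $\Sigma$, with distinct $\sigma,\tau$ adjacent when $M_j^{\tau\sigma}\ne0$ for some $j$ with $0\le j\le2h$.

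\begin{lemma}\label{edge}
If $\sigma$ and $\tau$ are adjacent, there is a matrix $U$ of harmonic forms of a common degree $j$, with $1\le j\le2h$, such that
\[
U(\xi)\in O(n)\quad(\xi\in S),\qquad U(x)\,x^\sigma=\pm x^\tau\quad(x\in X).
\]
The sign may depend on $x$.
\end{lemma}

\begin{proof}
Choose $j\le2h$ with $M=M_j^{\tau\sigma}\ne0$. For $x\in X$ put
\[
c(x)=\sum_{y\in X}\zeta_j(x\cdot y)\,\sigma(x\cdot y)\,\tau(x\cdot y).
\]
Apply \eqref{joint} for the embedding $\tau$ with $g(t)=\zeta_j(t)\sigma(t)$, and then for $\sigma$ with $g(t)=\zeta_j(t)\tau(t)$. This gives
\begin{equation}\label{singular}
M(x)\,x^\sigma=c(x)\,x^\tau,\qquad M(x)\T x^\tau=c(x)\,x^\sigma .
\end{equation}
For a vector $v\perp x$, condition \eqref{bal} gives a third identity:
\begin{equation}\label{critical}
(x^\tau)\T\,\partial_vM(x)\,x^\sigma=\sum_{y\in X}\zeta_j'(x\cdot y)\,\sigma(x\cdot y)\,\tau(x\cdot y)\,(v\cdot y)=0 .
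\end{equation}

By \eqref{singular}, $M(x)\T M(x)x^\sigma=c(x)^2x^\sigma$. The entries of $M\T M$ are forms of degree $2j\le4h$. So (G3) shows that $M\T M=\mu I$ for a form $\mu$ of degree $2j$. For $x\in X$ and $v\perp x$, equations \eqref{singular} and \eqref{critical} give
\[
\partial_v\mu(x)=2\,\big(M(x)x^\sigma\big)\T\partial_vM(x)\,x^\sigma=0 .
\]
Thus the forms $(\xi_i\partial_k-\xi_k\partial_i)\mu$, which have degree $2j$, vanish on $X$. By (G1) they are zero, so $\mu$ takes a constant value $\mu_0$ on $S$. We have $\mu_0>0$ because $M\ne0$.

The matrix $U=M/\sqrt{\mu_0}$ is orthogonal on $S$. By \eqref{singular}, $U(x)x^\sigma$ is a unit vector proportional to $x^\tau$, so it equals $\pm x^\tau$.

If $j$ were $0$, then $U$ would be constant, and $(x^\sigma\cdot y^\sigma)^2=(x^\tau\cdot y^\tau)^2$ for all $x,y\in X$. Then $\sigma$ and $\tau$ would agree on $K_0$, contrary to the choice of $\Sigma$.
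\end{proof}

\subsection{Bounding the degree of the field}

\begin{lemma}\label{clique}
Every clique of $\mathcal G$ has at most $b=3^{n^3}$ vertices.
\end{lemma}

\begin{proof}
Let $\sigma_0,\dots,\sigma_r$ be a clique. For $i\ne k$, let $U_{ik}$ be given by Lemma \ref{edge}, with $U_{ik}(x)x^{\sigma_k}=\pm x^{\sigma_i}$. Put $O_0=I$ and $O_i=U_{i0}$ for $i\ge1$.

For $i\ne k$, the entries of $W=O_i\T U_{ik}O_k$ are forms of a common degree at most $6h$, and $W(x)x^{\sigma_0}=\pm x^{\sigma_0}$ for all $x\in X$. By (G3), $W$ is scalar at every point. On the connected set $S$ it is also orthogonal and continuous, so it is identically $I$ or identically $-I$ there.

Thus $O_iO_k\T=\pm U_{ik}$ on $S$, with a constant sign. Its entries are spherical harmonics of a single degree $j\ge1$. So Proposition \ref{rigid} applies, with $\lambda_{ik}=j(j+n-2)$.
\end{proof}

\begin{lemma}\label{indep}
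Every independent set of $\mathcal G$ has fewer than $a=L^{7pd}$ vertices.
\end{lemma}

\begin{proof}
For generic $\sigma$, let $V_\sigma\subset\R^X$ consist of the functions $x\mapsto P(x)x_1^\sigma$, where $P$ is a form of degree $h$. By (G2),
\[
\dim V_\sigma=\binom{h+d}d\ge\Big(\frac{h+1}d\Big)^d\ge\Big(\frac{H}{dL^{6p}}\Big)^d .
\]
Let $\sigma\ne\tau$ be nonadjacent vertices, and let $P_1,P_2$ be forms of degree $h$. On $S$, the product $P_1P_2$ is a sum of spherical harmonics of degree at most $2h$. The reproducing property gives
\[
\sum_{y\in X}P_1(y)P_2(y)\,y^\tau(y^\sigma)\T=\sum_{j=0}^{2h}\int_SP_1(\xi)P_2(\xi)\,M_j^{\tau\sigma}(\xi)\,d\xi=0 .
\]
The $(1,1)$ entry of this identity says that $V_\sigma\perp V_\tau$. Since $\dim\R^X=N\le(2RH)^d$, an independent set has at most $(2dRL^{6p})^d<L^{7pd}$ vertices.
\end{proof}

By the Erd\H os--Szekeres form of Ramsey's theorem \cite{ES}, a graph with at least $\binom{a+b-1}b$ vertices has an independent set of size $a$ or a clique of size $b+1$. This binomial coefficient is at most $a^b$. So $\mathcal G$ has at most $a^b$ vertices, and Lemma \ref{generic} gives
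\begin{equation}\label{degree}
m\le3a^b .
\end{equation}

\subsection{Conclusion}

Choose distinct points $x,y$ belonging to one rich cell. They are not antipodal, since they project to the same facet. Put $\eta=1-(x\cdot y)^2\in K_0$. By \eqref{near},
\[
0<\eta\le|x-y|^2\le(4nR\rho)^2\le L^2\rho^2 .
\]
By \eqref{integral}, $L^2\eta$ is a nonzero algebraic integer. Each conjugate $\sigma(\eta)=1-(x^\sigma\cdot y^\sigma)^2$ lies in $(0,1]$, and one of them is $\eta$ itself. Taking the norm gives
\[
1\le L^{2m}\eta\le L^{2m+2}\rho^2 ,
\]
that is, $N\le L^{d(m+1)}$. With \eqref{degree}, this bounds $N$ in terms of $n$ and $A$.

To make the bound explicit, note that $\log L\le B^2$ and $B=(9n)^n(32n)^{n^2}A^{n+1}$. Therefore
\[
\log\log N\le\log(4d)+\log\log L+7pd\,3^{n^3}\log L\le e^{Cn^3}A^{2n+2}.
\]
This proves Theorem \ref{cluster}. \qed

\section{Proof of Theorem \ref{main}}

Let $N\ge2$ and $\rho=N^{-1/d}$. We first construct a comparison configuration $Y$. Take $N$ points of the equally spaced grid with $\lceil N^{1/d}\rceil$ points per side in the cube $[-\frac1{2\sqrt d},\frac1{2\sqrt d}]^d$, and lift them to $S$ by $z\mapsto(z,\sqrt{1-|z|^2})$. The minimum distance of $Y$ is at least $\rho/\sqrt d$, and all its inner products are positive.

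\emph{(a)} Let $X$ be balanced and maximize the minimum distance among $N$-point configurations. That distance is at least $\rho/\sqrt d$, so comparing volumes gives
\[
A(X)\le(1+2\sqrt d)^n\le(2n)^n .
\]
Theorem \ref{cluster} gives $N\le\exp\exp\exp(Cn^3)$. By Lemma \ref{arith}, there are finitely many such $X$ up to isometry.

\emph{(b)} Suppose $X$ minimizes $E_s$ for an unbounded set of $s$. We recall why it satisfies the hypotheses of (a); see also \cite{CK,CEKS}. As $s\to\infty$, $E_s^{-1/s}$ tends to the minimum distance, so $X$ maximizes that distance. Fix $x\in X$, and let $v_t$ be the component orthogonal to $x$ of the sum in \eqref{bal}. Since $X$ is a critical point of $E_s$,
\[
\sum_{t<1}(2-2t)^{-s/2-1}v_t=0
\]
for arbitrarily large $s$. If some $v_t$ were nonzero, the term with the largest such $t$ would dominate. So every $v_t$ is zero, and $X$ is balanced.

Universal optima in $S^{n-1}$ are a special case of (b). This proves the conjecture of Cohn and Kumar.

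\emph{(c)} Consider a universally optimal set of $N$ lines, and let $X$ be the set of $2N$ unit vectors on them. The lines minimize $\sum(1-(x\cdot y)^2)^{-s/2}$ for all $s>0$, so they maximize the minimum angle. Comparison with the lines through $Y$ shows that $X$ has minimum distance at least $\rho/\sqrt d$. Hence $A(X)\le(2n)^n$.

With $v_t$ as above, criticality gives $\sum_{0<t<1}t(1-t^2)^{-s/2-1}v_t=0$ for all $s>0$. So $v_t=0$ for $0<t<1$. Since $X=-X$ we have $v_{-t}=-v_t$, and hence $v_t=0$ for all $t$. Thus $X$ is balanced, and we conclude as in (a). \qed

\section{Proof of Theorem \ref{conseq}}

Here $\rho=N^{-1/d}$, and implied constants are independent of $N$.

\emph{(a)} Suppose that along a subsequence $X$ is a $2k$-design, where $k=\lfloor c/\rho\rfloor$ and $c>0$ is fixed. For $z\in S$ put $q(\xi)=\sum_{j\le k}Z_j(\xi,z)$. Then
\[
q(z)=\max_S|q|=\int_Sq^2=D,
\]
where $D\ge k^d/d!$ is the dimension of the space of polynomials of degree at most $k$ on $S$. By Bernstein's inequality on great circles, $q\ge D/2$ on the cap of angular radius $1/(2k)$ about $z$. The design property gives $\sum_{x\in X}q(x)^2=ND$. So this cap contains at most $4N/D=O(1)$ points of $X$.

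The part of $S$ in a ball of radius $\rho$ is covered by $O(1)$ such caps. Hence $A(X)=O(1)$, contradicting Theorem \ref{cluster}.

\emph{(b)} Let $j-1$ be the strength of $X$. Then $u(\xi)=\sum_{y\in X}Z_j(\xi,y)$ is a nonzero harmonic form of degree $j\ge1$, so it is not constant on $S$. Hence some form $(\xi_i\partial_k-\xi_k\partial_i)u$ is nonzero. By \eqref{bal}, the tangential gradient of $u$ vanishes on $X$, so this form vanishes on $X$. Its degree $j$ is $o(1/\rho)$ by (a).

\emph{(c)} Call two distinct points \emph{close} if their distance is at most $\rho$. Apply Lemma \ref{zeros} to the form in (b), on each facet of $[-1,1]^n$, with $H=\lceil2\sqrt d/\rho\rceil$. It shows that $X$ can be partitioned into $o(N)$ sets of diameter at most $\rho$. By the Cauchy--Schwarz inequality, the number of close pairs divided by $N$ tends to infinity. It therefore suffices to show that a minimizer of $E_s$ has $O(N)$ close pairs.

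Write $r^{-s}=f_1(r)+f_2(r)$, where
\[
f_1(r)=\frac1{\Gamma(s/2)}\int_0^{\rho^{-2}}e^{-ur^2}u^{s/2-1}\,du,\qquad
f_2(r)=\frac1{\Gamma(s/2)}\int_{\rho^{-2}}^\infty e^{-ur^2}u^{s/2-1}\,du .
\]
Let $I_1$ be the mean of $f_1(|x-y|)$ over $S\times S$. We claim that
\begin{equation}\label{upper}
\min E_s\le N^2I_1+O(N\rho^{-s}).
\end{equation}

For $s<d$, use independent uniform random points. The mean of $e^{-u|x-y|^2}$ is $O(u^{-d/2})$, so the mean of $f_2(|x-y|)$ is $O(\rho^{d-s})$. This gives \eqref{upper}.

For $s\ge d$ we use a theorem of Gigante and Leopardi \cite{GL}: for large $N$, the sphere has a partition into $N$ regions of equal measure, each of diameter $O(\rho)$ and each containing a cap of radius $c'\rho$, with $c'>0$ fixed. The centres of these caps are separated by a constant times $\rho$. From the integrals,
\[
f_1'(r)=O\big((\rho+r)^{-s-1}\big),\qquad f_2(r)=O(\rho\,r^{-s-1}).
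\]
Fix a centre $x$. For each other centre $y$, compare $f_1(|x-y|)$ with the mean of $f_1(|x-\cdot|)$ over the region of $y$. This gives
\[
\sum_{y\ne x}|x-y|^{-s}\le NI_1+O\Big(\rho\sum_{y\ne x}|x-y|^{-s-1}\Big)=NI_1+O(\rho^{-s}),
\]
where the last step uses the separation and $s+1>d$. So \eqref{upper} holds in this case too.

Now let $X$ be a minimizer. The kernel $f_1(|x-y|)$ is positive definite. Testing it against the counting measure of $X$ minus $N$ times the uniform measure gives $\sum_{x,y\in X}f_1(|x-y|)\ge N^2I_1$. Also $f_1(0)=O(\rho^{-s})$. With \eqref{upper} we obtain
\[
\sum_{x\ne y}f_2(|x-y|)=O(N\rho^{-s}).
\]
All terms are positive, and each close pair contributes at least $f_2(\rho)$, which is a positive constant times $\rho^{-s}$. So there are $O(N)$ close pairs. \qed

\section{What remains open}

The bound in Theorem \ref{main} is far too large for an enumeration. It does not decide whether a particular code, such as the $64$-point code in $\R^{14}$, is universally optimal. Lemma \ref{arith} uses the rational coefficients in \eqref{shell}, so the proof does not cover complex or quaternionic projective spaces. Finally, Theorem \ref{conseq} suggests a stronger question: is the strength of a balanced configuration in $S^{n-1}$, $n\ge3$, bounded in terms of $n$ alone?

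\end{document}
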